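\documentclass{article}

\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Prob}{\mathit{Prob}}
\newcommand{\cnt}{\mathit{cnt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\def\dd{\mathinner{.\,.}}

\title{Matching Weighted Sequences: Faster than Meet-in-the-Middle}
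\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{weighted sequence}, or Position-Weight Matrix, has a probability distribution over the alphabet at each of its positions.
Two weighted sequences of equal length \emph{match} under a threshold $\frac1z$ if some string has probability at least $\frac1z$ in both.
Since 2016, the best algorithms for deciding this have used meet-in-the-middle and about $\sqrt z$ time.
We break this bound for every constant-sized alphabet.
For a constant $\eps>0$ depending only on the alphabet size, we test whether two weighted sequences of length $n$ match in $\Oh(n+z^{1/2-\eps})$ time,
and we find all occurrences of a weighted pattern in a weighted text of length $n$ in $\Oh(nz^{1/2-\eps})$ time.

Both results follow from a general theorem.
If a small automaton accepts at most $z$ strings, all of one length $\Oh(\log z)$, then those satisfying a constant number of linear constraints
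can be counted deterministically in $\Oh(z^{1/2-\eps})$ time.
Thus the square-root barrier, recently broken for Subset Sum, also falls for Multichoice Knapsack with classes of bounded size,
for Subset Balancing with every fixed coefficient set, and for integer programs over a box with a constant number of inequalities.
The core is an $\Oh(M^{k/2-1})$-time algorithm for $k$-SUM, for a large even $k$, on lists of length $M$ whose iterated sumsets grow slowly.
\end{abstract}

\section{Introduction}\label{sec:intro}
We study pattern matching in which both the text and the pattern are uncertain.
Both are given as \emph{weighted sequences}: each position carries a probability distribution over an alphabet $\Sigma$,
and the probability of a string is the product of the probabilities of its letters.
A typical case is a binding profile searched for in sequencing reads with quality scores; there $|\Sigma|=4$.

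Fix a threshold $\frac1z$.
In the \emph{Weighted Consensus} problem we are given two weighted sequences of the same length and we look for a string whose probability is at least $\frac1z$ in each.
In the \emph{General Weighted Pattern Matching} (GWPM) problem we ask this for every alignment of a weighted pattern with a weighted text of length $n$.

At most $z$ strings pass the threshold in one sequence, so $z$ is the size of the search space.
After taking logarithms, the two conditions become linear inequalities.
Hence Weighted Consensus is a form of \emph{Multichoice Knapsack}, in which one picks an item from each class subject to bounds on the total weight and the total value.
For such problems, meet-in-the-middle~\cite{HS} takes about the square root of the size of the search space.
This paper shows that the square root is not the true complexity.

\subsection{Previous Results}
If the pattern is an ordinary string, its occurrences can be found in $\Oh(n\log z)$ time~\cite{KPR}.
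Barton, Kociumaka, Liu, Pissis, and Radoszewski~\cite{BKLPR} showed that $\floor z$ ordinary strings describe all the sufficiently probable factors of a weighted text,
and derived an index of size $\Oh(nz)$ with optimal query time.
We work in their model.

For weighted patterns over a constant-sized alphabet, Kociumaka, Pissis, and Radoszewski~\cite{KPR} solved Weighted Consensus in $\Oh(n+\sqrt z\log\log z)$ time and GWPM in $\Oh(n\sqrt z\log\log z)$ time.
They also proved that a smaller exponent of $z$ would improve the $2^{n/2}$ bound of Horowitz and Sahni~\cite{HS} for Subset Sum with $n$ items.

That bound fell in 2026.
A preprint by OpenAI~\cite{OAI} gives a randomised $\Oh(2^{0.49n})$-time algorithm, Li and Ye~\cite{LY} give another algorithm with exponent below $\frac12$,
and deterministic algorithms have followed; see~\cite{DET} and the references there.
These results remove the evidence that $\sqrt z$ is optimal, but they do not improve it.
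One difficulty is the alphabet: if a choice among three letters is encoded by two items, then $n$ positions cost $4^{0.49n}$, far more than $3^{n/2}$.
The other is present already for two letters: under biased probabilities, the $z$ candidates form an exponentially small part of all strings.

Beyond two choices per position, faster algorithms are known in special cases.
In \emph{Subset Balancing} one seeks a non-trivial vanishing combination of $n$ given integers with coefficients from a fixed set $C$.
The bound $|C|^{n/2}$ has been beaten for $C=\{-1,0,1\}$ by Mucha et al.~\cite{MNPW} and for several further sets by Randolph and W\k{e}grzycki~\cite{RW}; see also~\cite{GFHP}.
At the opposite extreme lies $k$-SUM, with $k$ positions and $M$ choices at each.
Its classic $M^{\ceil{k/2}}$ bound has been improved for $k=3$~\cite{AV} and for all odd $k$~\cite{CIMY}, but no exponent below $k/2$ is known.

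\subsection{Our Contribution}
For every alphabet of constant size $\sigma$, we solve Weighted Consensus in $\Oh(n+z^{1/2-\eps})$ time and GWPM in $\Oh(nz^{1/2-\eps})$ time,
where $\eps>0$ depends only on $\sigma$ (Theorem~\ref{thm:gwpm}).
To our knowledge, this is the first improvement of the exponent of~\cite{KPR}, even for $\sigma=2$.

The underlying result (Theorem~\ref{thm:aut}) applies to any search space that consists of at most $z$ strings of a common length $\Oh(\log z)$ and is recognised by a small automaton.
We count its members that satisfy a system of linear equations and $\Oh(1)$ linear inequalities in $\Oh(z^{1/2-\eps})$ time.
This beats the square root of the size of the search space for Multichoice Knapsack with classes of bounded size, for Subset Balancing with \emph{every} fixed coefficient set,
for Subset Sum with a prescribed linear number of chosen items, and for integer programs over a box (Corollary~\ref{cor:app}).
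In the last case $\eps$ does not depend on the ranges of the variables.

All the algorithms are deterministic and their bounds hold in the worst case.
The savings are very small: the proof gives $\eps=2^{-\Oh(\sigma^8)}$.
In particular, we do not improve the exponent of~\cite{OAI} for Subset Sum itself.

\subsection{Comparison of Our Techniques with the Previous Work}
We count the solutions modulo an integer $p$ slightly larger than the meet-in-the-middle bound, and subtract the false ones.
This scheme appears in the co-nondeterministic 3SUM algorithm of Carmosino et al.~\cite{CGIMPS} and it is the outline of~\cite{OAI}.
As in~\cite{OAI}, false solutions are found by the representation technique of Howgrave-Graham and Joux~\cite{HGJ}, skipping all pairs that agree as integers.
In~\cite{OAI}, the modular count is estimated by Fourier sampling that relies on numerical inequalities specific to two choices,
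and inputs with few distinct sums need separate treatment.

We carry out both steps using a single property of the input: the $h$-fold sumsets of its parts grow slowly with $h$.
Some iterated sumset is then almost invariant under one more addition, like a F{\o}lner set in group theory, and we tile the integers with its translates.
A pigeonhole argument over many scales finds two blocks of the input for which a tile is almost a Cartesian product, whatever additive relations the numbers satisfy.
Within a tile, the count is a bilinear form given by a Kronecker product of two matrices.
We write the first matrix as a sparse matrix plus a matrix of low rank.
Meet-in-the-middle gains on the sparse part, and the Fast Fourier Transform gains on the low-rank part.

Such decompositions are the subject of matrix rigidity.
They were found by Alman and Williams~\cite{AW} for Walsh--Hadamard matrices, by Alman~\cite{Alm} and Kivva~\cite{Kiv} for Kronecker products,
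and by Dvir and Liu~\cite{DL} for Toeplitz matrices.
We need a Toeplitz version with an explicit power saving in the rank.
We prove it as a tool, combining the triangular factorisations of~\cite{Alm,Kiv} with the Fourier matrices of coprime orders of~\cite{DL}.

\subsection{Structure of the Paper}
Section~\ref{sec:prelim} defines the problems, including a restricted version of $k$-SUM.
Sections~\ref{sec:rigid} and~\ref{sec:tile} provide the matrix decompositions and the tilings.
We solve the restricted $k$-SUM for small integers in Section~\ref{sec:small} and in general in Section~\ref{sec:large}.
Section~\ref{sec:aut} derives the theorem on automata and Section~\ref{sec:gwpm} applies it to weighted sequences.
The role of the alphabet size is discussed in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Weighted Sequences and Weighted Consensus}
A weighted sequence $X$ of length $n$ over $\Sigma$ specifies a probability distribution $p^{(X)}_i$ on $\Sigma$ for each $i\in\{1,\ldots,n\}$.
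Its restriction to positions $i,\ldots,j$ is denoted by $X[i\dd j]$.
For a string $S\in\Sigma^n$ we write $\Prob_X(S)=\prod_{i=1}^n p^{(X)}_i(S[i])$.
We assume $z\ge2$. Logarithms are binary.

\begin{problem}[Weighted Consensus]~\\
\textbf{Input:} Weighted sequences $X$ and $Y$ of length $n$ and a threshold $\frac1z$.\\
\textbf{Output:} A string $S$ with $\Prob_X(S)\ge\frac1z$ and $\Prob_Y(S)\ge\frac1z$ (a \emph{consensus string}), if one exists.
\end{problem}

\begin{problem}[General Weighted Pattern Matching]~\\
\textbf{Input:} Weighted sequences $X$ of length $n$ and $Y$ of length $m\le n$, and a threshold $\frac1z$.\\
\textbf{Output:} All positions $i$ such that $X[i\dd i+m-1]$ and $Y$ have a consensus string.
\end{problem}

\subsection{Lists and Sumsets}
A \emph{list} is a finite sequence of integers; equal entries are always counted separately.
The \emph{sum list} of several lists has one entry for each way of choosing an entry from every one of them, namely the sum of the chosen entries.
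For sets $C,C'\subseteq\Z$, let $C+C'=\{c+c':c\in C,\,c'\in C'\}$.
By $hC$ we denote the set $C+\cdots+C$ with $h$ summands, where $0C=\{0\}$.
For a list $L$, the set $hL$ is formed from the set of values of $L$.

\begin{definition}
Let $M\ge2$ be an integer.
A list $L$ is \emph{$\kappa$-tame} (with respect to $M$) if $|hL|\le (h+1)^{\kappa\log M}=M^{\kappa\log(h+1)}$ for every integer $h\ge0$.
\end{definition}

\begin{observation}\label{obs:tame}~
\begin{enumerate}[(a)]
\item A list of subset sums of at most $\kappa\log M$ fixed integers is $\kappa$-tame.
\item Reducing the entries of a $\kappa$-tame list modulo a positive integer $p$ gives a $(\kappa+1)$-tame list.
\end{enumerate}
\end{observation}
\begin{proof}
In (a), an element of $hL$ is a combination of the fixed integers with coefficients in $\{0,\ldots,h\}$.
In (b), let $L'$ be the reduced list.
Each element of $hL'$ lies in $[0,hp]$ and is congruent to an element of $hL$, so $|hL'|\le(h+1)|hL|$.
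\end{proof}

\begin{problem}[$\kappa$-Tame $k$-SUM, for even $k$]~\\
\textbf{Input:} An integer $t$ and non-empty lists $L_1,\ldots,L_k$ of length at most $M$, of which the first $k/2$ are $\kappa$-tame.
All the integers have $(\log M)^{\Oh(1)}$ bits.\\
\textbf{Output:} The number of \emph{solutions}, that is, of entries equal to $t$ in the sum list of $L_1,\ldots,L_k$.
\end{problem}

In Sections~\ref{sec:rigid}--\ref{sec:large}, the parameters $k$ and $\kappa\ge1$ are constants, $M$ is sufficiently large, and $\Ot$ hides factors $(\log M)^{\Oh(1)}$.
We write $H=M^{k/2}$ for the meet-in-the-middle bound.
Every list and finite set there has size $M^{\Oh(1)}$ and every integer has $\Ot(1)$ bits.
In particular, a non-zero integer has $\Ot(1)$ prime divisors.
We also use that the first $r$ primes are of magnitude $\Ot(r)$ and can be generated in $\Ot(r)$ time.

\paragraph{\bf Model of computation.}
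As in~\cite{BKLPR,KPR}, we use a word RAM with words of $\Omega(\log(nz))$ bits and the log-probability representation.
That is, every non-zero probability $p$, including $\frac1z$, is given by its \emph{cost}: an integer of $\Oh(1)$ words equal to $\log\frac1p$ times a common positive scale.
The alphabet size $\sigma\ge2$ is a constant.

\section{Sparse Plus Low-Rank Decompositions}\label{sec:rigid}
We say that a matrix over a field is \emph{$(s,r)$-decomposable} if it equals $S+R$, where $S$ has at most $s$ non-zero entries in each row and $R$ has rank at most $r$.
The identity $(S+R)(S'+R')=SS'+SR'+R(S'+R')$ gives the following rule.

\begin{observation}\label{obs:prod}
The product of an $(s,r)$-decomposable matrix and an $(s',r')$-decomposable matrix is $(ss',r+r')$-decomposable.
\end{observation}

\subsection{Kronecker Powers}
Call a square matrix $E$ a \emph{layer} if there is a set $I$ of indices such that $E(x,y)\ne0$ and $x\ne y$ imply $x\notin I$ and $y\in I$.
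The identity, transposes of layers, and direct sums of layers are layers.

\begin{lemma}\label{lem:kron}
Let $F$ be an invertible matrix of order $d\ge2$, let $\ell\ge2\ceil{\log d}$ and $u\ge1$ be integers, and let $0<\theta\le1$.
Then $F^{\otimes u}$ is
$$\Big((ed\ell/\theta)^{\theta u},\ \ 4\ell\, e^{-\theta^2u/(2\ell^2)}\,d^u\Big)\text{-decomposable.}$$
\end{lemma}
\begin{proof}
An upper triangular matrix of order $d$ with unit diagonal is a product of $\ceil{\log d}$ layers.
This follows by induction, splitting the indices into two halves:
$$\begin{pmatrix}T_1&T_3\\0&T_2\end{pmatrix}=\begin{pmatrix}T_1&0\\0&T_2\end{pmatrix}\begin{pmatrix}\mathrm{Id}&T_1^{-1}T_3\\0&\mathrm{Id}\end{pmatrix}.$$
By Gaussian elimination, $F$ is therefore a product, in some order, of a permutation matrix, a diagonal matrix, and $\ell$ layers.
Kronecker powers of the first two are $(1,0)$-decomposable.

Consider a layer $E$ with its set $I$ and put $\theta'=\theta/\ell$.
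Call an index $x\in\{1,\ldots,d\}^u$ \emph{typical} if the number of its coordinates in $I$ differs from $u|I|/d$ by at most $\theta'u/2$.
By Hoeffding's inequality, at most $2e^{-\theta'^2u/2}d^u$ indices are not typical.
The entries of $E^{\otimes u}$ whose row or column is not typical thus form a matrix of rank at most $4e^{-\theta'^2u/2}d^u$.

If $E^{\otimes u}(x,y)\ne0$, then $x_i\notin I$ and $y_i\in I$ at every coordinate where $x$ and $y$ differ.
For typical $x$ and $y$ there are at most $\theta'u$ such coordinates.
So each row has at most $\sum_{j\le\theta'u}\binom uj d^j\le(ed/\theta')^{\theta'u}$ remaining non-zero entries.
Observation~\ref{obs:prod} completes the proof.
\end{proof}

\subsection{Toeplitz Matrices}
A matrix $T$ indexed by $\{0,\ldots,q-1\}$ is \emph{Toeplitz} if $T(i,j)$ depends only on $j-i$.

\begin{lemma}\label{lem:toep}
There is an absolute constant $c_0\in(0,1)$ such that for every $\alpha\in(0,1)$ there is an integer $\mu=\mu(\alpha)$ with the following property.
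If $\pi\equiv1\pmod\mu$ is a prime, then every Toeplitz matrix of order $q$ over $\F_\pi$ is $\big(\Oh(q^\alpha),\Oh(q^{1-c_0\alpha^5})\big)$-decomposable.
The decomposition can be found with $\Oh(q^6+\pi)$ field operations.
The hidden constants depend only on $\alpha$.
\end{lemma}
\begin{proof}
Let $\theta=\alpha/16$ and $x=\ceil{c_1\theta^{-4}}$ for a large absolute constant $c_1$, and let $\ell=2\ceil{\log(2x)}$.
Let $d_1,\ldots,d_r$ be the primes in $(x,2x]$ and let $\mu$ be their product.
We have $r=\Omega(x/\log x)$ and $\theta\ge x^{-1/4}$.
Hence, if $c_1$ is large enough,
\begin{equation}\label{eq:x}
2e\ell/\theta\le x\qquad\text{and}\qquad \theta^3r/(2\ell^2)\ge\ln4 .
\end{equation}

We first decompose $F=F_1^{\otimes u}\otimes\cdots\otimes F_r^{\otimes u}$, where $F_i$ is any invertible matrix of order $d_i$.
Write $F_i^{\otimes u}=S_i+R_i$ by Lemma~\ref{lem:kron}.
By~\eqref{eq:x}, a row of $S_i$ has at most $x^{2\theta u}$ non-zero entries, while a row of $R_i$ has length $d_i^u\le x^{2u}$.
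Expand $F=\bigotimes_i(S_i+R_i)$ into $2^r$ terms.
A term with fewer than $\theta r$ factors $R_i$ has at most $x^{4\theta ru}\le\mu^{4\theta u}$ non-zero entries per row.
Any other term has rank at most
$$(4\ell)^r e^{-\theta^3ru/(2\ell^2)}\mu^u\le(4\ell)^r(\mu/4)^u.$$
So $F$ is $\big(\Oh(\mu^{4\theta u}),\Oh((\mu/4)^u)\big)$-decomposable.

Next, let $\Gamma$ be a matrix indexed by the group $\Z_\mu^u$ in which each entry depends only on the difference of its indices.
The field $\F_\pi$ has a primitive $\mu$-th root of unity, so $\Gamma=F^{-1}\Delta F$, where $\Delta$ is diagonal and $F$ is the Fourier matrix of the group.
By the Chinese remainder theorem, $F$ and $F^{-1}$ have the form considered above, up to the order of rows and columns.
By Observation~\ref{obs:prod}, $\Gamma$ is $\big(\Oh(\mu^{8\theta u}),\Oh((\mu/4)^u)\big)$-decomposable.

Finally, let $\nu=(\mu+1)/2$ and let $u$ be the least positive integer with $\nu^u\ge q$.
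Map each index in $\{0,\ldots,q-1\}$ to the vector of its $u$ digits in base $\nu$.
A difference of two digits lies in $\{1-\nu,\ldots,\nu-1\}$, so it is determined by its residue modulo $\mu$.
Hence the difference of two digit vectors in $\Z_\mu^u$ determines the difference of the two indices, and the Toeplitz matrix is a submatrix of some $\Gamma$.
Since $\mu\le\nu^2$ and $\nu^u\le\nu q$,
$$\mu^{8\theta u}\le(\nu q)^{\alpha}\qquad\text{and}\qquad(\mu/4)^u\le\nu^u2^{-u}\le\nu\, q^{1-1/\log\nu}.$$
Moreover, $\log\nu\le x\log(2x)\le1/(c_0\alpha^5)$ for a suitable absolute constant $c_0$.
The construction consists of a search for the root of unity and of explicit operations on matrices of order at most $\mu^u=\Oh(q^2)$.
\end{proof}

\subsection{Difference Matrices}
Our matrices are indexed by scattered integers rather than by intervals.
Hashing reduces this case to the previous one.

\begin{lemma}\label{lem:diff}
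Let $\alpha\in(0,1)$ be a constant and let $\pi=\Ot(1)$ be a prime as in Lemma~\ref{lem:toep}.
Let $\Phi,C,\Psi\subseteq\Z$ be non-empty finite sets with $\Phi+C\subseteq\Psi$, and let $g:\Z\to\F_\pi$ vanish outside $C$.
Define $G(\phi,\psi)=g(\psi-\phi)$ for $\phi\in\Phi$ and $\psi\in\Psi$.
In $\Ot(|\Psi|^6)$ time one can compute:
\begin{enumerate}[(a)]
\item a decomposition $G=S+R'R''$ in which $S$ has $\Ot(|\Psi|^\alpha)$ non-zero entries per row and $R'$ has $\Ot(|\Psi|^{1-c_0\alpha^5})$ columns;
\item a data structure that, given a vector $x\in\F_\pi^\Phi$, returns $x^{\mathsf T}G$ in $\Ot(|\Psi|)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that a prime $q$ \emph{isolates} $\psi\in\Psi$ if no other element of $\Psi$ is congruent to $\psi$ modulo $q$.
Only $\Ot(|\Psi|)$ primes fail to isolate a given $\psi$.
So there is a number $r=\Ot(|\Psi|)$ such that every $\psi$ is isolated by at least half of the first $r$ primes.
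For any subset of $\Psi$, one of these primes isolates at least half of its elements.
Repeating this, we partition $\Psi$ in $\Ot(|\Psi|^2)$ time into $\Ot(1)$ classes, each isolated by one prime $q=\Ot(|\Psi|)$.

Fix a class and its prime $q$, and let $g_q(j)$ be the sum of $g(c)$ over $c\in C$ with $c\equiv j\pmod q$.
Let $\phi\in\Phi$ and let $\psi$ belong to the class.
If $c\in C$ and $c\equiv\psi-\phi$, then $\phi+c$ is an element of $\Psi$ congruent to $\psi$, so $c=\psi-\phi$.
Therefore $G(\phi,\psi)=g_q(\psi-\phi)$.
Thus the columns of $G$ in this class are obtained from the circulant matrix $(g_q(j-i))_{0\le i,j<q}$ by selecting distinct columns and selecting rows, possibly with repetitions.
These operations increase neither the rank nor the number of non-zero entries per row.

For (a), we apply Lemma~\ref{lem:toep} to each class, place the results side by side, and factorise the low-rank part by Gaussian elimination.
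For (b), we add up the entries of $x$ by residues modulo $q$ and compute one cyclic convolution of length $q$ per class.
With the Fast Fourier Transform, each takes $\Ot(q)$ time.
\end{proof}

\section{Tiling the Integers}\label{sec:tile}
We cover $\Z$ by translates $v+\Phi$ of a finite set $\Phi$, using not many more than necessary.
The numbers $v$ are called \emph{origins}.
Each entry of a list $A$ is assigned to one tile, and each entry of a list $B$ is sent to all the enlarged tiles $v+\Psi$ that contain it.

\begin{lemma}\label{lem:tile}
Let $\Phi\subseteq\Z$ be a non-empty finite set and let $\Psi$, $A$, $B$ be lists with $|\Psi|\ge|\Phi|$.
In $\Ot(|A|+|B||\Psi|/|\Phi|+|\Psi|^5)$ time one can compute an integer $Q=\Ot(|\Phi|^2)$, a set $\V\subseteq\Z$ that is a union of $\Ot(Q/|\Phi|)$ residue classes modulo $Q$, and:
\begin{itemize}
\item for each entry $a$ of $A$, one \emph{left record} $(v,\phi)\in\V\times\Phi$ with $a=v+\phi$;
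\item for each pair of entries $b$ of $B$ and $\psi$ of $\Psi$ with $b-\psi\in\V$, the \emph{right record} $(b-\psi,\psi)$.
\end{itemize}
The number of right records is $\Ot(|B||\Psi|/|\Phi|)$.
\end{lemma}
\begin{proof}
Let $Q$ be the least prime that divides no difference of two distinct elements of $\Phi$.
Then $|\Phi|\le Q=\Ot(|\Phi|^2)$.
A random translate of $\Phi$ in $\Z_Q$ covers any fixed residue with probability $|\Phi|/Q$.
So we can greedily add translates, each covering at least this fraction of the uncovered residues.
This gives, in $\Ot(Q^2|\Phi|)$ time, a set $V\subseteq\Z_Q$ with $V+\Phi=\Z_Q$ and $|V|\le1+(Q/|\Phi|)\ln Q$.

Every shift $V+y$ has the same two properties.
On average over $y\in\Z_Q$, exactly $|B||\Psi||V|/Q$ pairs $(b,\psi)$ satisfy $(b-\psi)\bmod Q\in V+y$.
From the numbers of entries of $B$ and $\Psi$ in each residue class, we find in $\Ot(Q^2)$ time a shift that does not exceed the average.
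Let $\V$ be its preimage in $\Z$.
For each residue $j$, we store one $\phi$ with $j-\phi\in\V$ and all the entries $\psi$ with $j-\psi\in\V$.
The records are read from this table.
\end{proof}

\section{Counting in a Small Universe}\label{sec:small}
In this section we solve $\kappa$-Tame $k$-SUM in $\Ot(H/M^2)$ time when all the entries lie in $[0,U]$, where $U=HM^\beta$ for a given constant $\beta\ge1$.
Meet-in-the-middle takes $\Ot(H)$ time on such instances and the Fast Fourier Transform takes $\Ot(U)$ time, so we have to beat both.

For a positive integer $D$, let
$$\gamma=\ceil{\kappa\log(D+1)},\qquad K=2\gamma+3,\qquad\alpha=\frac1{4\gamma},\qquad\delta=c_0\alpha^5 .$$
We fix $D$ so that
\begin{equation}\label{eq:D}
K\gamma/D\le\delta/8 .
\end{equation}
This only requires $D$ to exceed a constant multiple of $\gamma^7$, so $D=\Oh(\kappa^7\log^7(2\kappa))$ suffices.
Let $s_0$ be the least even integer with $s_0\ge8(\beta+2)/\delta$, and let $n_0=s_0K^D$.
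We assume that $k$ is even and at least $k_0(\kappa,\beta):=12\gamma n_0+4$.

\subsection{Two Almost Independent Blocks}
Take a complete $K$-ary tree of depth $D$ and distribute $n_0$ tame lists among its leaves, $s_0$ to each.
For a node $w$, let $n_w$ be the number of lists in its subtree and let $C_w$ be the set of values of their sum list.
By tameness,
\begin{equation}\label{eq:growth}
|hC_w|\le M^{\gamma n_w}\qquad\text{for }0\le h\le D .
\end{equation}

\begin{lemma}\label{lem:node}
There is a node $w$ of some depth $h<D$, with children $w_1,\ldots,w_K$, such that $\Lambda=M^{n_w/K}$ satisfies
$$\prod_{i=1}^K|(h+1)C_{w_i}|\le\Lambda^{\delta/8}\,|hC_w| .$$
\end{lemma}
\begin{proof}
Let $P_h$ be the product of $|hC_w|$ over the $K^h$ nodes $w$ of depth $h$.
We have $P_0=1$, and $P_D\le M^{\gamma n_0}$ by~\eqref{eq:growth}.
Hence $P_{h+1}/P_h\le M^{\gamma n_0/D}$ for some $h<D$.
This quotient is the product, over the nodes $w$ of depth $h$, of the ratios $\prod_i|(h+1)C_{w_i}|\,/\,|hC_w|$.
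As $n_w=n_0/K^h$, one of the ratios is at most $M^{\gamma n_w/D}=\Lambda^{K\gamma/D}$.
Now use~\eqref{eq:D}.
\end{proof}

We find such a node by computing all the sets in~\eqref{eq:growth}.
Note that $\Lambda\ge M^{s_0}$.
The \emph{first block} consists of the lists below $w_1$, and the \emph{second block} of the lists below $w_2,\ldots,w_K$.
For $i\in\{1,2\}$, let $g_i(c)$ be the multiplicity of $c$ in the sum list of the $i$-th block, let $C_i=\{c:g_i(c)>0\}$, and define
$$\Phi_i=hC_i,\qquad\Psi_i=(h+1)C_i,\qquad G_i(\phi,\psi)=g_i(\psi-\phi)\quad\text{for }\phi\in\Phi_i,\ \psi\in\Psi_i .$$
Let $\Phi=\Phi_1+\Phi_2=hC_w$.
Lemma~\ref{lem:node} and~\eqref{eq:growth} yield
\begin{equation}\label{eq:blocks}
|\Psi_1||\Psi_2|\le\Lambda^{\delta/8}|\Phi|\qquad\text{and}\qquad|\Psi_1|\le\Lambda^\gamma .
\end{equation}

\subsection{Counting Algorithm}
The number $k-n_w$ of lists outside the blocks is even; we divide them into two equal groups.
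Let $A$ be the sum list of the first group, and let $B$ be the sum list of the second group with each entry $y$ replaced by $t-y$.
Then $|A|,|B|\le H\Lambda^{-K/2}$, and the number of solutions is
$$N=\sum_{a\in A}\ \sum_{b\in B}\ \sum_{c_1+c_2=b-a}g_1(c_1)g_2(c_2).$$

We apply Lemma~\ref{lem:tile} to $\Phi$, $A$, $B$, and the list $\Psi$ that has an entry $\psi_1+\psi_2$ for each pair $(\psi_1,\psi_2)\in\Psi_1\times\Psi_2$.
For each $\phi\in\Phi$ we fix one representation $\phi=\phi_1+\phi_2$ with $\phi_i\in\Phi_i$.
Left records then have the form $(v,\phi_1,\phi_2)$ and right records have the form $(v,\psi_1,\psi_2)$; both are counted with multiplicities.
By~\eqref{eq:blocks}, there are at most $H\Lambda^{-K/2}$ left records and $\Ot(H\Lambda^{-K/2+\delta/8})$ right records.

\begin{lemma}\label{lem:form}
The number of solutions satisfies
\begin{equation}\label{eq:form}
N=\sum_{v\in\V}\ \ \sum_{\text{left }(v,\phi_1,\phi_2)}\ \ \sum_{\text{right }(v,\psi_1,\psi_2)}G_1(\phi_1,\psi_1)\,G_2(\phi_2,\psi_2).
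\end{equation}
\end{lemma}
\begin{proof}
Fix entries $a$ and $b$ and let $(v,\phi_1,\phi_2)$ be the record of $a$.
Since $v\in\V$, the records of $b$ with origin $v$ correspond to all the pairs in $\Psi_1\times\Psi_2$ with $\psi_1+\psi_2=b-v$.
After substituting $c_i=\psi_i-\phi_i$, this condition reads $c_1+c_2=b-a$.
Every such pair in $C_1\times C_2$ is obtained exactly once, because $\phi_i+C_i\subseteq\Psi_i$.
\end{proof}

As $N\le M^k$, it suffices to compute $N$ modulo each of the first $\ceil{k\log M}+1$ primes $\pi\equiv1\pmod{\mu(\alpha)}$.
By the prime number theorem for arithmetic progressions, they are of magnitude $\Ot(1)$.
We fix one of them and work over $\F_\pi$.

If $|\Psi_1|\le\Lambda^{1/4}$, we set $S=G_1$ and use no low-rank part.
Otherwise we apply Lemma~\ref{lem:diff}(a) to $G_1$.
By~\eqref{eq:blocks} and the choice of $\alpha$, in both cases $G_1=S+R'R''$, where $S$ has $\Ot(\Lambda^{1/4})$ non-zero entries per row and $R'$ has
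\begin{equation}\label{eq:rank}
\rho=\Ot\big(|\Psi_1|\Lambda^{-\delta/4}\big)
\end{equation}
columns.
This splits the sum~\eqref{eq:form} into two parts, which we evaluate separately.

\subsubsection{The Sparse Part}
Divide the $K-1$ subtrees of the second block into two equal groups, with sum lists $C'$ and $C''$ of length at most $\Lambda^{(K-1)/2}$.
Then $G_2(\phi_2,\psi_2)$ is the number of pairs of entries $c'$ of $C'$ and $c''$ of $C''$ with $\phi_2+c'=\psi_2-c''$.

For each left record $(v,\phi_1,\phi_2)$, each $\psi_1$ with $S(\phi_1,\psi_1)\ne0$, and each entry $c'$, we create a left key $(v,\psi_1,\phi_2+c')$ of weight $S(\phi_1,\psi_1)$.
For each right record $(v,\psi_1,\psi_2)$ and each entry $c''$, we create a right key $(v,\psi_1,\psi_2-c'')$ of weight $1$.
The contribution of $S$ to~\eqref{eq:form} is the sum, over distinct keys, of the total left weight times the total right weight.
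We obtain it by sorting the keys, in time
$$\Ot\big(H\Lambda^{-K/2}\,(\Lambda^{1/4}+\Lambda^{\delta/8})\,\Lambda^{(K-1)/2}\big)=\Ot(H\Lambda^{-1/4}).$$

\subsubsection{The Low-Rank Part}
Only the origins of left records matter.
They lie in $[-DkU,kU]$, and $Q=\Ot(|\Phi|^2)=\Ot(U)$.
As $\V$ consists of $\Ot(Q/|\Phi|)$ residue classes modulo $Q$, there are $\Ot(U/|\Phi|)$ such origins.
For each of them and each $j\in\{1,\ldots,\rho\}$, define vectors $x_{v,j}\in\F_\pi^{\Phi_2}$ and $y_{v,j}\in\F_\pi^{\Psi_2}$ by
$$x_{v,j}(\phi_2)=\sum_{\text{left }(v,\phi_1,\phi_2)}R'(\phi_1,j),\qquad y_{v,j}(\psi_2)=\sum_{\text{right }(v,\psi_1,\psi_2)}R''(j,\psi_1).$$
The contribution of $R'R''$ to~\eqref{eq:form} equals $\sum_{v,j}x_{v,j}^{\mathsf T}G_2\,y_{v,j}$.

Each record contributes to $\rho=\Ot(\Lambda^\gamma)$ vectors.
Since $K/2=\gamma+\frac32$, these additions take $\Ot(H\Lambda^{-K/2+\delta/8+\gamma})=\Ot(H/\Lambda)$ time in total.
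For one pair $(v,j)$, initialising the vectors and evaluating $x_{v,j}^{\mathsf T}G_2\,y_{v,j}$ by Lemma~\ref{lem:diff}(b) takes $\Ot(|\Psi_2|)$ time.
By~\eqref{eq:rank} and~\eqref{eq:blocks}, the total over all the pairs is
$$\Ot\Big(\frac U{|\Phi|}\cdot|\Psi_1|\Lambda^{-\delta/4}\cdot|\Psi_2|\Big)=\Ot\big(HM^\beta\Lambda^{-\delta/8}\big).$$

\subsubsection{Running Time Analysis}
The choice of $s_0$ gives $\Lambda^{\delta/8}\ge M^{\beta+2}$ and $\Lambda^{1/4}\ge M^2$.
So both parts, and also the generation of $A$, $B$, and the records, take $\Ot(H/M^2)$ time.
The sumsets and the list $\Psi$ have size at most $M^{\gamma n_0}$.
Computing them and the functions $g_i$, together with the preprocessing in Lemmas~\ref{lem:diff} and~\ref{lem:tile}, takes $\Ot(M^{6\gamma n_0})$ time.
This is $\Ot(H/M^2)$ because $k\ge12\gamma n_0+4$.
Finally, $K^D=2^{\Oh(\kappa^8)}$.
We have proved the following result.

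\begin{theorem}\label{thm:small}
For all $\kappa,\beta\ge1$ there is $k_0(\kappa,\beta)\le\beta\cdot2^{\Oh(\kappa^8)}$ such that, for every even $k\ge k_0(\kappa,\beta)$,
the $\kappa$-Tame $k$-SUM problem with entries in $[0,M^{k/2+\beta}]$ can be solved in $\Ot(M^{k/2-2})$ time.
\end{theorem}

\section{Counting in an Arbitrary Universe}\label{sec:large}
We now drop the restriction on the entries.
Given a modulus $p$, call a choice of entries from $L_1,\ldots,L_k$ a \emph{false solution} if its sum is congruent to $t$ modulo $p$ but differs from $t$.
We construct a modulus that is small enough for Theorem~\ref{thm:small} and for which the false solutions are easy to count.

Fix an integer $J=\Oh(\kappa\log(2\kappa))$ with $J\ge1$ and $4\kappa\log(J+1)\le J/2$.
Let $k$ be even and at least $\max\{k_0(\kappa+1,J+3),\,5J+4\}$.
Let $g(c)$ be the multiplicity of $c$ in the sum list of the tame lists $L_1,\ldots,L_4$, and let $C=\{c:g(c)>0\}$.
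We have $|0C|=1$ and $|JC|\le M^{J/2}$.
Hence, for some $h<J$, the sets $\Phi=hC$ and $\Psi=(h+1)C$ satisfy
$$|\Psi|\le\sqrt M\,|\Phi|\qquad\text{and}\qquad|\Psi|\le M^{J/2}.$$

From the other $k-4$ lists we form $A$ and $B$ as in Section~\ref{sec:small}.
Thus $|A|,|B|\le H/M^2$, and solutions correspond to the equation $a+c=b$.
We apply Lemma~\ref{lem:tile} to $\Phi$, $\Psi$, $A$, and $B$.
As $|\Psi|^5\le H/M^2$, it takes $\Ot(H/M^{3/2})$ time and returns $\Ot(H/M^{3/2})$ records and an integer $Q=\Ot(M^J)$.
A \emph{$p$-collision} is a pair of a left record $(v,\phi)$ and a right record $(v',\psi)$ with $v\equiv v'\pmod p$ and $v\ne v'$.

\begin{lemma}\label{lem:false}
If $Q$ divides $p$, then the number of false solutions is the sum of $g(\psi-\phi)$ over all $p$-collisions.
\end{lemma}
\begin{proof}
Fix entries $a$ and $b$ and let $(v,\phi)$ be the record of $a$.
For $c\in C$, put $\psi=\phi+c\in\Psi$ and $v'=b-\psi$; then $v-v'=a+c-b$.
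If this is a non-zero multiple of $p$, then $v'\in\V$, because $\V$ has period $Q$.
So $(v',\psi)$ is a record of $b$ and forms a $p$-collision with $(v,\phi)$.
Conversely, a $p$-collision of $(v,\phi)$ with a record $(v',\psi)$ of $b$ for which $g(\psi-\phi)>0$ arises in this way from exactly one $c\in C$, namely $\psi-\phi$.
\end{proof}

We build the modulus one prime at a time, a derandomisation device used in~\cite{CL,FKP}.

\begin{lemma}\label{lem:mod}
In $\Ot(H/M^{5/4})$ time one can find a multiple $p\le HM^{J+3}$ of $Q$ and list all the $p$-collisions.
\end{lemma}
\begin{proof}
For a given $p$, we can count the $p$-collisions in $\Ot(H/M^{3/2})$ time: by sorting, we count the pairs of records with congruent origins and subtract the pairs with equal origins.

Let $r=\ceil{M^{1/4}}$.
We start with $p=Q$, for which there are $\Ot(H^2)$ collisions.
In one round we try each of the first $r$ primes $q$, and replace $p$ by the number $\mathrm{lcm}(p,q)$ with the fewest collisions.
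A collision survives only if $q$ divides the non-zero integer $v-v'$, which happens for $\Ot(1)$ primes.
So a round multiplies the number of collisions by at most $\Ot(1/r)$, and it multiplies $p$ by at most $\Ot(r)$.
We perform $2k+8$ rounds, each in $\Ot(rH/M^{3/2})$ time.
As $r^{2k+8}=\Theta(HM^2)$, we are left with $\Ot(H/M^2)$ collisions and with $p=\Ot(HM^{J+2})$, which is at most $HM^{J+3}$ for large $M$.

To list the collisions, we group the left and the right records by origin, and sort the groups by the origin modulo $p$.
For every left group and right group with congruent origins we output all their pairs, unless the origins are equal.
At most one right group is skipped for each left group, so the time is near-linear in the number of records and collisions.
\end{proof}

It remains to count all the choices whose sum is congruent to $t$ modulo $p$.
We reduce every entry to $\{0,\ldots,p-1\}$.
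By Observation~\ref{obs:tame}(b), the first $k/2$ lists are then $(\kappa+1)$-tame.
We apply Theorem~\ref{thm:small} with $\beta=J+3$ to the targets $(t\bmod p)+ip$ for $0\le i<k$ and add the results.
Subtracting the number given by Lemmas~\ref{lem:false} and~\ref{lem:mod} leaves the number of solutions.
The total time is $\Ot(H/M^{5/4})$, which proves our main technical result.

\begin{theorem}\label{thm:ksum}
For every $\kappa\ge1$ there is $k_1=2^{\Oh(\kappa^8)}$ such that, for every even $k\ge k_1$,
the $\kappa$-Tame $k$-SUM problem can be solved deterministically in $\Oh(M^{k/2-1})$ time.
\end{theorem}

\section{Search Spaces Given by Automata}\label{sec:aut}
A \emph{linear constraint} on a string $S\in\Sigma^n$ is an equation $\sum_{i=1}^nw_i(S[i])=W$ or an inequality $\sum_{i=1}^nw_i(S[i])\le W$, where $W$ and all the $w_i(a)$ are integers.
Suppose that we are given a deterministic automaton for a language $\LL\subseteq\Sigma^n$, with $n\ge1$, and a system of linear constraints of which $\Oh(1)$ are inequalities.
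Let $z\ge\max\{2,|\LL|\}$ be such that $n\le c\log z$ for a constant $c\ge1$ and the whole input has $(\log z)^{\Oh(1)}$ bits.
Our aim is to count the strings of $\LL$ that satisfy the system.
We first remove the inequalities by the usual scaling method; compare~\cite{NLZ}.

\begin{lemma}\label{lem:ineq}
In $(\log z)^{\Oh(1)}$ time one can construct linear equations such that every string satisfying the system satisfies exactly one of them, and every other string satisfies none.
\end{lemma}
\begin{proof}
Consider one inequality.
After adding constants, we may assume that all $w_i(a)\ge0$, and also $W\ge0$, since otherwise there are no solutions.
Choose $\ell$ so that all these numbers are below $2^\ell$.
For a string $S$ and $0\le j\le\ell$, let
$$s_j=\floor{W/2^j}-\sum_{i=1}^n\floor{w_i(S[i])/2^j}.$$
Then $s_\ell=0$ and $2s_{j+1}-n\le s_j\le2s_{j+1}+1$.
In particular, $s_{j+1}\ge n$ implies $s_j\ge n$, and $s_j\ge0$ implies $s_{j+1}\ge0$.
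Hence the inequality, which reads $s_0\ge0$, holds if and only if $0\le s_0<n$ or, for some $j<\ell$, we have $0\le s_{j+1}<n\le s_j<2n$.
These $\ell+1$ cases are mutually exclusive.
Enumerating the values of $s_0$, or of $s_{j+1}$ and $s_j$, splits the inequality into $\Oh((\ell+1)n^2)$ exclusive cases, each described by at most two linear equations.

We take all combinations of cases for the $\Oh(1)$ inequalities and add the original equations to each.
This gives exclusive systems of the form $e_0(S)=e_1(S)=\cdots=0$.
If an integer $\Gamma$ exceeds all possible values $|e_j(S)|$, such a system is equivalent to the single equation $\sum_j\Gamma^je_j(S)=0$.
\end{proof}

So it suffices to count the solutions of one equation $\sum_iw_i(S[i])=t$.
Let $\kappa=2c\sigma$, let $k$ be the least even number allowed by Theorem~\ref{thm:ksum}, and put $\zeta=\ceil{z^{1/k}}$ and $M=\sigma\zeta$.

\begin{lemma}\label{lem:cut}
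The language $\LL$ is a disjoint union of $(\log z)^{\Oh(1)}$ concatenations $\LL_1\LL_2\cdots\LL_k$, where each $\LL_j$ is a non-empty set of at most $M$ strings of equal length.
They can be constructed in $M(\log z)^{\Oh(1)}$ time.
\end{lemma}
\begin{proof}
Assume $\LL\ne\emptyset$.
We remove the states that lie on no accepting run and merge the accepting states.
As $\LL\subseteq\Sigma^n$, all the paths between two given states now have the same length.
Let $\cnt(u)$ be the number of paths from a state $u$ to the accepting state.
Along an accepting run, $\cnt$ starts from $|\LL|\le\zeta^k$, never increases, and ends at $1$.

With such a run we associate states $u_0,\ldots,u_k$.
The state $u_0$ is initial, $u_k$ is accepting, and for $0<j<k$ the state $u_j$ is the first one on the run with $\cnt(u_j)\le\zeta^{k-j}$.
Fix a sequence of states that has these end points and satisfies these bounds; there are $(\log z)^{\Oh(1)}$ of them.
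For $j<k$, let $\LL_j$ consist of the labels of the paths from $u_{j-1}$ to $u_j$ on which every state except the last has $\cnt>\zeta^{k-j}$.
Let $\LL_k$ consist of the labels of all the paths from $u_{k-1}$ to $u_k$.
The strings associated with this sequence are exactly those in $\LL_1\cdots\LL_k$.
We discard the sequence if some $\LL_j$ is empty.

We have $|\LL_k|=\cnt(u_{k-1})\le\zeta$.
Let $j<k$.
If $u_{j-1}=u_j$, then $\LL_j$ contains only the empty string.
Otherwise, delete the last letter from each string of $\LL_j$.
The resulting strings have equal length, and each is a prefix of more than $\zeta^{k-j}$ of the at most $\zeta^{k-j+1}$ strings accepted from $u_{j-1}$.
So there are at most $\zeta$ of them, and $|\LL_j|\le\sigma\zeta$.
Each $\LL_j$ is listed by enumerating the paths between two vertices of an acyclic graph, which takes $(\log z)^{\Oh(1)}$ time per path.
\end{proof}

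Consider one concatenation.
Each factor $\LL_j$ occupies a fixed interval of positions; let $L_j$ be the list of the total weights of its strings on this interval.
At least $k/2$ of the intervals have length at most $2n/k\le2c\log M$.
The entries of the corresponding lists are subset sums of at most $2c\sigma\log M$ weights $w_i(a)$, so these lists are $\kappa$-tame by Observation~\ref{obs:tame}(a).
After reordering the lists, Theorem~\ref{thm:ksum} counts the solutions in $\Oh(M^{k/2-1})=\Oh(z^{1/2-1/k})$ time.

Altogether there are $(\log z)^{\Oh(1)}$ such calls.
To find a solution, we fix its letters one by one, which takes at most $\sigma n$ further counts.
Setting $\eps=\frac1{2k}$ absorbs all the polylogarithmic factors, and we obtain the following theorem.

\begin{theorem}\label{thm:aut}
For all constants $\sigma\ge2$ and $c\ge1$ there is $\eps=2^{-\Oh((c\sigma)^8)}>0$ with the following property.
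Let $z\ge2$, $|\Sigma|=\sigma$, and $n\le c\log z$.
Given a deterministic automaton for a language $\LL\subseteq\Sigma^n$ with $|\LL|\le z$, and a system of linear equations and $\Oh(1)$ linear inequalities, of $(\log z)^{\Oh(1)}$ bits in total,
one can count the strings of $\LL$ that satisfy the system, and find one if it exists, deterministically in $\Oh(z^{1/2-\eps})$ time.
\end{theorem}

A linear objective can be optimised within the same bound by binary search, using one more inequality.
We record some special cases.

\begin{corollary}\label{cor:app}
In each case below, let the input have $(\log N)^{\Oh(1)}$ bits.
Then the solutions can be counted, and one can be found, deterministically in $\Oh(N^{1/2-\eps})$ time for a constant $\eps>0$.
\begin{enumerate}[(a)]
\item Multichoice Knapsack with classes of size at most $\lambda$. Here $N$ is the product of the class sizes and $\eps$ depends only on $\lambda$.
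\item The equation $\sum_{i=1}^nx_iw_i=t$ over $x\in C^n$, for a fixed finite set $C\subseteq\Z$ with $|C|\ge2$, optionally with $x\ne0$ as in Subset Balancing.
Here $N=|C|^n$ and $\eps$ depends only on $|C|$.
\item Subset Sum or Knapsack in which exactly $\floor{\tau n}$ of the $n$ items are chosen, for a fixed $\tau\in(0,1)$.
Here $N=\binom n{\floor{\tau n}}$ and $\eps$ depends only on $\tau$.
\item Integer programs with variables $x_i\in\{0,\ldots,u_i\}$, linear equations, and $\Oh(1)$ further linear inequalities.
Here $N=\prod_i(u_i+1)$ and $\eps$ is an absolute constant.
\end{enumerate}
\end{corollary}
\begin{proof}
We use Theorem~\ref{thm:aut} with $z=N$.
In (a), at most $\log N$ classes remain after removing those with one item; each becomes a position.
In (b) we have $n\le\log N$, and the automaton can exclude the zero vector.
In (c) the automaton counts the chosen items, and $n=\Oh(\log N)$.
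In (d) we write each $x_i$ in binary with $\ceil{\log(u_i+1)}\le2\log(u_i+1)$ bits.
An automaton with $\Oh(\log N)$ states checks the bounds $x_i\le u_i$, and we take $\sigma=c=2$.
\end{proof}

\section{Weighted Consensus and Pattern Matching}\label{sec:gwpm}
Costs of probabilities may be much longer than $(\log z)^{\Oh(1)}$ bits.
We shorten them by the method of Frank and Tardos~\cite{FT}.
We recall the argument to show that its running time does not depend on the word size.

\begin{lemma}[\cite{FT}]\label{lem:ft}
Given $u\in\Z^d$ with entries of $\Oh(1)$ words, one can compute in $d^{\Oh(1)}$ time a vector $\bar u\in\Z^d$ with entries of $\Oh(d^3)$ bits
such that $u\cdot y$ and $\bar u\cdot y$ have the same sign for all $y\in\{-1,0,1\}^d$.
\end{lemma}
\begin{proof}
Given a rational vector $x$ of dimension $d$ and a rational $\eta\in(0,1)$, the algorithm of~\cite{LLL} finds in polynomial time $v\in\Z^d$ and a positive integer $q\le2^{d(d+1)/4}\eta^{-d}$ with $\|qx-v\|_\infty\le\eta$.
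Let $u\ne0$ and $a=\|u\|_\infty$.
We run it with $\eta=\frac1{4d}$ on $u/a$ rounded to $\Theta(d^2)$ bits, so that $\|qu/a-v\|_\infty\le\frac1{2d}$.
The integer vector $u'=qu-av$ satisfies $\|u'\|_\infty\le\frac a{2d}$ and vanishes wherever $u$ has an entry $0$ or $\pm a$.
Since $q(u\cdot y)=a(v\cdot y)+u'\cdot y$, the sign of $u\cdot y$ is that of $v\cdot y$ if the latter is non-zero, and that of $u'\cdot y$ otherwise.

We repeat this with $u'$ until the vector is zero.
The support shrinks in each step, so we obtain at most $d$ vectors $v_1,v_2,\ldots$, with entries of $\Oh(d^2)$ bits.
We return $\sum_j\Gamma^{d-j}v_j$ for a sufficiently large $\Gamma=2^{\Oh(d^2)}$.
Every intermediate number fits in $\Oh(d^3)$ words.
\end{proof}

Consider weighted sequences $X$ and $Y$ of equal length.
We first restrict attention to few positions, as in~\cite{KPR}.
The \emph{heavy string} of a weighted sequence has a most probable letter at each position.
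Let $I$ be the set of positions where the heavy strings of $X$ and $Y$ differ.
At such a position, any letter differs from one of the two heavy letters, so its probability is at most $\frac12$ in $X$ or in $Y$.
A consensus string $S$ thus satisfies $z^{-2}\le\Prob_X(S)\Prob_Y(S)\le2^{-|I|}$, and none exists if $|I|>2\log z$.
Outside $I$, choosing the common heavy letter decreases neither probability, so we fix these letters.
The case $I=\emptyset$ is then immediate; assume that $1\le|I|\le2\log z$.

Let $Z$ be the cost of $\frac1z$.
It remains to choose, at the positions of $I$, letters that have non-zero probability in both sequences, subject to two linear inequalities:
in each sequence, their total cost must not exceed $Z$ minus the cost of the fixed letters.
We apply Lemma~\ref{lem:ft} to the vector of the coefficients and the right-hand side of each inequality.
In $(\log z)^{\Oh(1)}$ time, this gives equivalent inequalities of $(\log z)^{\Oh(1)}$ bits.

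We now describe the search space by an automaton.
Let $T=|I|\ceil{\log z}$.
If a letter at a position of $I$ has cost $y$ in $X$, define its \emph{rounded cost} as $\floor{yT/Z}$.
Let $\LL$ be the set of strings of permitted letters on $I$ whose total rounded cost is at most $T$.
It is recognised by an automaton with $\Oh(|I|\,T)$ states that stores the position and the partial sum.

Every solution costs at most $Z$ on $I$, so it belongs to $\LL$.
On the other hand, a string of $\LL$ has cost at most $(T+|I|)Z/T\le(1+1/\log z)Z$ in $X$.
Its probability in $X$ restricted to $I$ is therefore at least $z^{-1-1/\log z}=\frac1{2z}$, whence $|\LL|\le2z$.
Theorem~\ref{thm:aut}, with $c=2$ and with $2z$ in place of $z$, now finds the missing letters or reports that there are none, in $\Oh(z^{1/2-\eps})$ time.

For GWPM, we compute the heavy strings of the text and the pattern, the prefix sums of their costs,
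and a structure for constant-time longest common extension queries between them, all in $\Oh(n)$ time~\cite{Gus}.
For each alignment, $\Oh(\log z)$ queries either produce $I$ or show that $|I|>2\log z$.
The costs of the fixed letters follow from the prefix sums in $\Oh(\log z)$ time, and we proceed as above.
This gives the announced bounds.

\begin{theorem}\label{thm:gwpm}
For every constant alphabet size $\sigma$ there is $\eps=2^{-\Oh(\sigma^8)}>0$ such that
Weighted Consensus can be solved in $\Oh(n+z^{1/2-\eps})$ time and General Weighted Pattern Matching in $\Oh(nz^{1/2-\eps})$ time.
Both algorithms are deterministic.
\end{theorem}

\section{Conclusions}\label{sec:concl}
We have shown that, over every constant-sized alphabet, weighted sequences can be matched in time polynomially below $\sqrt z$ per alignment.
The only property of the weights that we used is the slow growth of their iterated sumsets, which is why the result extends to search spaces given by small automata.

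Some dependence on the alphabet is unavoidable without progress on general $k$-SUM, by a reduction of the kind given in~\cite{KPR}.
Take $k$ lists of $M$ integers of absolute value at most $U$.
For each entry $a$ of the $i$-th list, create a letter at position $i$ with probability $2^{a/U}/(4M)$ in $X$ and $2^{-a/U}/(4M)$ in $Y$.
Give the remaining probability to one extra letter in $X$ and to a different extra letter in $Y$.
For $z=(4M)^k$, the consensus strings are exactly the choices with sum zero.
Hence a running time of $z^{1/2-\eps}(n\sigma)^{\Oh(1)}$ with an absolute $\eps>0$ would solve $k$-SUM in $M^{(1/2-\eps)k+\Oh(1)}$ time.

This obstacle leaves room for a much better dependence than ours.
The exponential loss in $\sigma$ comes from the tree in Lemma~\ref{lem:node}, and we ask whether $\eps=\sigma^{-\Oh(1)}$ is possible.

\end{document}
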